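# Ben-Or's Bound with Coin Flips and Curved Boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Does a set with many connected components remain hard to recognize when the algorithm may flip coins? Ben-Or showed that a deterministic algebraic computation tree for a set with $N$ components in $\mathbb{R}^n$ has depth $\Omega(\log N)-O(n)$. Randomized counterparts are known for hyperplane arrangements and polyhedra, while for lower-dimensional sets the randomized statement is false.

We study arbitrary semialgebraic sets, with no assumption of linearity, smoothness or general position. Let $N$ count the components of the interior, and let $h$ be the depth of a randomized tree with two-sided error. (1) For every set, $\log N=O(h\log n+n^2)$. (2) For sets defined by any number of polynomials of degree at most $d$, $\log N=O(h+n^2\log d)$. This is Ben-Or's bound with a larger additive term, and it also holds for randomized decision trees of degree $d$. (3) Yao's extensions to the Euler characteristic and the total Betti number fail for randomized trees, even for full-dimensional sets.

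The main tool is a singly exponential bound on the number of corners of a singular hypersurface, which we prove using the minimal model program.

## 1 Introduction

Counting connected components is the standard way to prove lower bounds for computation over the reals. The method was developed by Dobkin and Lipton [DL79] and by Steele and Yao [SY82], and took its general form in the theorem of Ben-Or [Ben83]. Its strength is that it asks nothing about the shape of the components.

Randomization breaks the argument. Consider the $n!$ points whose coordinates are a permutation of $1,\dots,n$. Membership can be tested in $O(n)$ steps by comparing $\prod_i(t-x_i)$ with $\prod_i(t-i)$ at a random $t$ (cf. [BKL93]). Here the components are single points. But even for open components, every tree in the distribution may overlook part of the boundary, and thereby merge all of them into one.

> *Does the number of full-dimensional components bound the randomized complexity of an arbitrary semialgebraic set?*

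We show that it does, once that number is large enough in terms of the dimension.

### 1.1 Model and Results

A *computation tree* takes an input $x\in\mathbb{R}^n$. Each internal node either applies one of $+,-,\times,/$ to inputs, real constants or earlier results, or branches three ways on the sign of such a value. Division by zero never occurs. A *decision tree of degree $d$* has only branching nodes, each testing a polynomial of degree at most $d$. Leaves are labeled Yes or No.

A *randomized tree of depth $h$* is a Borel probability distribution over trees of depth at most $h$. It *recognizes* $S$ if it errs with probability at most $1/3$ on every input. Throughout, $n,d\ge2$, logarithms are binary, and all implied constants are absolute.

**Arbitrary sets.** Our first result does not depend on how the set is described.

**Theorem 1.** *Let $S\subseteq\mathbb{R}^n$ be a semialgebraic set whose interior has $N$ connected components. If a randomized computation tree of depth $h$ recognizes $S$, then*
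$$\log N=O(h\log n+n^2).$$

We place a test point near the lexicographically smallest point of each component. From there we try $n$ escape routes that follow the boundary and do not depend on the tree. A reliable tree must block all of them along a single computation path. This pins the test point to a corner of the hypersurface tested on that path, and it remains to count corners.

**Sets of bounded degree.** The factor $\log n$ pays for a union bound over the routes. When the degrees are bounded, an entropy argument replaces it.

**Theorem 2.** *Suppose in addition that $S$ is a Boolean combination of any number of polynomial inequalities of degree at most $d$. Then*
$$\log N=O(h+n^2\log d).$$
*The same bound holds for every semialgebraic set recognized by a randomized decision tree of degree $d$ and depth $h$.*

Thus $h=\Omega(\log N)$ as soon as $N\ge d^{Cn^2}$, for an absolute constant $C$. This order cannot be improved: a product of $n$ unions of $m$ intervals has $m^n$ components and is recognized with $O(n\log m)$ comparisons.

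Both theorems fall short of the deterministic bound in their additive term, which is quadratic rather than linear in $n$. In particular, they give nothing when $N=n!$.

**Higher Betti numbers.** Yao [Yao95, Yao97] showed that, for deterministic trees, $N$ can be replaced by the Euler characteristic or the total Betti number. No such extension of our results is possible.

**Theorem 3.** *For all $n=3^t$ and $m\ge3$ there is a set $S\subseteq\mathbb{R}^n$, defined by linear inequalities and equal to the interior of its closure, such that $|\chi(S)|\ge m^n$ and a randomized linear decision tree of depth $O(n^{0.9}\log m)$ recognizes $S$.*

Since $m$ is arbitrary, no additive term depending only on $n$ can repair the bound.

### 1.2 Related Work

The closest results concern sets bounded by hyperplanes. Grigoriev, Karpinski, Meyer auf der Heide and Smolensky [GKMS96] proved lower bounds for randomized decision trees recognizing arrangements and polyhedra with many faces. Grigoriev and Karpinski [GK97] treated Knapsack for randomized computation trees, and Grigoriev [Gri99] treated arrangements and polyhedra in that model, including Element Distinctness. Test points with hierarchically small offsets come from this line of work. There, the leading terms of the tested polynomials are taken along flags of affine subspaces, which a curved and singular boundary does not provide.

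Bürgisser, Karpinski and Lickteig [BKL93] gave randomized lower bounds of a different kind for irreducible algebraic sets. For general sets, one can derandomize at a polynomial cost, following Cucker, Karpinski, Koiran, Lickteig and Werther [CKKLW95], and then apply Ben-Or's theorem. Alternatively, bounding the total degree of the boundary by $2^{O(h)}$ gives $\log N=O(nh)$. Our theorems reduce this factor $n$ to $\log n$ and to a constant, respectively.

Charging components to extreme points is classical [Mil64]; Bei, Chen and Zhang [BCZ13] use it for the nonsmooth chambers formed by convex sets. Our entropy argument is modeled on Shearer's inequality [CFGS86]. Theorem 3 uses Boppana's algorithm for recursive majority (see [SW86]).

## 2 Preliminaries

We write $x_{<j}=(x_1,\dots,x_{j-1})$ and $x_{\le j}=(x_1,\dots,x_j)$. A *component* always means a component of the interior of $S$.

**Normalizing the trees.** We make four standard reductions.

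- *Finite support* (as in [CKKLW95]). There are finitely many tree shapes. For each shape, making an error is a semialgebraic condition on the input and the constants. Hence the error events, indexed by the input, have finite VC dimension. By [VC71], some finite sample of trees has error at most $0.4$ on all inputs simultaneously. For decision trees of degree $d$, it follows that $S$ is itself defined in degree $d$.
- *No division.* Numerators and denominators can be stored separately, at a constant factor in depth.
- *Small error.* A majority vote reduces the error to any $\delta>0$.
- *Boundedness.* We intersect $S$ with an open ball that meets every component. This does not decrease $N$.

The resulting depth is $h'=O(h\log(1/\delta)+n)$.

The *polynomial of a leaf* is the product $g$ of the polynomials tested on the way to it, omitting those that are identically zero. If $x$ reaches the leaf and $g(x)\ne0$, then the whole connected component of $x$ in $\mathbb{R}^n\setminus\{g=0\}$ reaches that leaf.

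**Divisors and volumes.** Varieties are complex, and terminology follows [KM98]. We write $E\preceq E'$ if $E'-E$ is $\mathbb{Q}$-linearly equivalent to an effective divisor. On a normal projective variety of dimension $r$, let
$$\operatorname{vol}(E)=\limsup_{m\to\infty}\frac{h^0(mE)}{m^r/r!}.$$
Volume is homogeneous of degree $r$ and monotone under $\preceq$. It does not decrease under pushforward by a birational morphism. It is continuous on $\mathbb{Q}$-Cartier classes and equals $E^r$ when $E$ is nef [Laz04, §2.2].

We need three known results.

**Lemma 4** ([BCHM10, Cor. 1.4.2], [KM98, Cor. 3.44]). *Let $Y$ be smooth and projective of dimension $r$, and let $p:Y\to\mathbb{P}^r$ be generically finite. Let $D$ be a reduced simple normal crossing divisor, $A$ a general very ample divisor, and $\eta\in(0,1)$ rational. Finitely many $(K_Y+D+\eta A)$-negative divisorial contractions and flips over $\mathbb{P}^r$ lead to a $\mathbb{Q}$-factorial dlt pair $(Y',D'+\eta A')$ with $K_{Y'}+D'+\eta A'$ nef over $\mathbb{P}^r$.*

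The cited results apply because $D+\eta A$ is $\mathbb{Q}$-linearly equivalent to a klt boundary, and every divisor is big over $\mathbb{P}^r$.

**Lemma 5** (cone theorem, [Fuj11, Thm. 1.1]). *For a projective log canonical pair $(Y',\Delta)$ of dimension $r$, the closed cone of curves is generated by its $(K_{Y'}+\Delta)$-nonnegative part and by curves $C$ with $-2r\le(K_{Y'}+\Delta)\cdot C<0$.*

**Lemma 6** (adjunction, [KM98, Cor. 5.52], [K+92, 16.6–16.7]). *Let $(Y',\Delta)$ be a $\mathbb{Q}$-factorial dlt pair, and let $Z$ have coefficient one in $\Delta$. Then $Z$ is normal and $(K_{Y'}+\Delta)|_Z\sim_{\mathbb{Q}}K_Z+\Theta$, where the different $\Theta$ is effective. A prime divisor of $Z$ has coefficient at least $1/2$ in $\Theta$ if it lies in $\operatorname{Sing}Y'$ or in another prime divisor of coefficient one in $\Delta$.*

## 3 Counting Corners

### 3.1 Warmup: The Plane

Suppose that a component coincides near the origin with the quadrant $x_1,x_2>0$. Take the test point $(\epsilon_1,\epsilon_2)$ with $\epsilon_2\ll\epsilon_1$, and let $g$ be the polynomial of its leaf. There are two escape routes: decrease $x_2$, or decrease $x_1$.

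To block the first route, $g$ must vanish on the line $x_2=0$. To block the second, $g$ need not vanish on $x_1=0$, since a factor $x_1-x_2$ will do. However, $g$ must vanish at the origin after all powers of $x_2$ are divided out. So $g$ singles out a curve, and then a point on that curve.

In higher dimension a route can break down by itself. For example, a route along the wall $x_1x_3=x_2^5$, with $x_2\neq0$ fixed, runs to infinity as $x_1\to0$. Such places must be counted as corners too, and the usual bound from iterated discriminants is doubly exponential in $n$. We use a volume that loses only a factor $2^r$ in dimension $r$.

### 3.2 Stages and Floors

Fix an integer $c\ge2n+1$.

**Definition 1.** For $1\le r\le n$, an *$r$-stage* is a smooth irreducible variety $X$ with an étale map $(x_1,\dots,x_r):X\to\mathbb{C}^r$. It comes with a smooth projective compactification $Y$ such that $D=Y\setminus X$ is a simple normal crossing divisor and the map extends to $p:Y\to\mathbb{P}^r$. Let $H$ be the pullback of the hyperplane at infinity, and put
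$$v(X)=\operatorname{vol}(K_Y+D+cH).$$
A *$0$-stage* is a point, with $v=1$.

The ramification divisor of $p$ is effective and linearly equivalent to $K_Y+(r+1)H$. Hence
$$(c-r-1)H\preceq K_Y+D+cH,\tag{1}$$
and in particular $v(X)\ge1$.

For a nonzero polynomial $F(x_1,\dots,x_r)$, let $X[F]$ be the stage $X\setminus\{F=0\}$, compactified by a blow-up of $Y$. We take $X[1]=X$. Pushing forward to $Y$ and using (1) gives
$$v(X[F])\le2^r\,v(X)\qquad\text{if }\deg F\le c-n-1.\tag{2}$$

We will use only finitely many varieties. Let $k\subset\mathbb{C}$ be a countable algebraically closed field, stable under conjugation, over which all of them are defined. A point of $\mathbb{C}^r$, or of an $r$-stage, is *generic* if its $r$ coordinates are algebraically independent over $k$. An *analytic path* is a map that is real-analytic on a neighborhood of $[0,1]$.

**Lemma 7.** *Every $r$-stage $X$ with $r\ge1$ is an open subset of a normal projective variety $Y'$ to which $p$ extends, with the following structure. There are finitely many subvarieties $W\subseteq Y'\setminus X$ lying over $\mathbb{C}^r$, called the* floors *of $X$. Each is an $(r-1)$-stage under the map $x_{<r}$ and carries an integer $e(W)\ge1$. Moreover:*

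*(a) $\sum_W e(W)\,v(W)\le2^r\,v(X)$.*

*(b) For generic $a\in\mathbb{C}^{r-1}$, only finitely many points of $Y'\setminus X$ lie over the line $\{a\}\times\mathbb{C}$, and each belongs to a floor.*

*(c) For $\epsilon>0$, call $z\in X$ an* $\epsilon$-lift *of $w\in W$ if some path from $w$ to $z$, contained in $X$ except for $w$, projects to $s\mapsto(x_{<r}(w),\,x_r(w)+s\epsilon)$, $0\le s\le 1$. Then $w$ has at most $e(W)$ $\epsilon$-lifts.*

*(d) Let $\gamma$ be an analytic path in $W$ with $\gamma(0)$ generic. For all sufficiently small $\epsilon>0$, every $\epsilon$-lift of $\gamma(0)$ is the start of an analytic path in $X$ with coordinates $(x_{<r}(\gamma(s)),\,x_r(\gamma(s))+\epsilon)$.*

The proof is in Appendix A. A *corner* of an $n$-stage $X_n$ is a chain $X_n,X_{n-1},\dots,X_0$ of successive floors. Iterating (a) gives
$$\sum_{\text{corners}}\ \prod_{j=0}^{n-1}e(X_j)\le2^{n(n+1)/2}\,v(X_n).\tag{3}$$
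The next lemma, proved in Appendix B, connects the right side to computation.

**Lemma 8.** *For a nonzero polynomial $g$, the stage $X_g=\mathbb{C}^n\setminus\{g=0\}$ satisfies $v(X_g)\le(\deg g+c)^n$. If $g$ is computed by $\ell$ operations $+,-,\times$, then $v(X_g)\le2^{\ell+1}(\ell+c+2)^n$.*

## 4 Lower Bounds

For $1\le j\le n$, let $\mathcal{F}_j$ be a finite set of irreducible polynomials in $x_1,\dots,x_j$, taken up to scalars, of degree at most $c-n-1$. These sets will be empty for Theorem 1.

Form a finite collection of stages as follows. Start with $X_g$ for the polynomials $g$ of all leaves of all trees in the support. For every $j$-stage $X$ in the collection with $j\ge 1$, and every $F\in\mathcal{F}_j\cup\{1\}$, add the floors of $X[F]$. Choose $k$ so that $S$, the trees, and all the data of Lemma 7 for these stages are defined over it.

### 4.1 Test Points and Escape Routes

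We will choose positive reals $\epsilon_1,\dots,\epsilon_n$, in this order. For each component $U$, define the *test point* $x^U$ by
$$\varphi_j^U=\inf\{x_j:\ x\in U,\ x_{<j}=x^U_{<j}\},\qquad x_j^U=\varphi_j^U+\epsilon_j .$$
The infimum is taken over a finite union of bounded open intervals, so it is not attained. Let $\sigma_j^U$ be the segment $s\mapsto(x^U_{<j},\,x_j^U-s\epsilon_j)$, $0\le s\le1$.

**Marked paths.** A *marked path of type $(U,j)$* is defined recursively. In a $j$-stage, it is any path that projects to $\sigma_j^U$. In an $r$-stage $X$ with $r>j$, it is any path obtained by Lemma 7(d), with $\epsilon=\epsilon_r$, from a marked path of that type in a floor of some $X[F]$. There are finitely many marked paths, and those in $r$-stages depend only on $\epsilon_1,\dots,\epsilon_r$.

**Choosing the offsets.** Take $\epsilon_j$ transcendental over $k(\epsilon_1,\dots,\epsilon_{j-1})$ and so small that the following hold for every $U$.

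1. The point $x^U_{\le j}$ lies in the projection of $U$.
2. For every $j$-stage $X$ and every $F\in\mathcal{F}_j\cup\{1\}$, the variety $Y'$ associated with $X[F]$ has no point outside $X[F]$ over $\{x^U_{<j}\}\times(\varphi_j^U,x_j^U]$.
3. Lemma 7(d) applies, with $\epsilon=\epsilon_j$, to every marked path in a $(j-1)$-stage.

These are finitely many conditions, and Lemma 7 lets us meet them provided that the relevant points are generic. Genericity holds by induction. The component $U$ is definable over the real closed field $k\cap\mathbb{R}$, so $\varphi_j^U$ is algebraic over $k(x^U_{<j})$. Likewise, on a floor of a $j$-stage, $x_j$ is algebraic over $k(x_{<j})$. Adding $\epsilon_j$ therefore keeps the test points and the starting points of marked paths generic.

In particular, $(x^U_{<j},\varphi_j^U)$ lies on exactly one irreducible hypersurface of $\mathbb{C}^j$ defined over $k$. Call its equation $F_j^U$. At this point $\partial F_j^U/\partial x_j\ne0$.

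The next lemma shows that the escape routes do not depend on the tree.

**Lemma 9.** *All marked paths of type $(U,j)$ in $n$-stages that start at $x^U$ coincide as paths in $\mathbb{C}^n$. If such a path $\gamma$ exists, then there is a point $y_j^U\in\mathbb{R}^n\setminus S$ with the following property. For every leaf polynomial $g$ with $\gamma\subseteq X_g$, the points $x^U$ and $y_j^U$ are connected in $\mathbb{R}^n\setminus\{g=0\}$.*

*Proof.* The first $j$ coordinates of $\gamma$ are $\sigma_j^U$. For $i>j$, the path $(\gamma_{<i},\gamma_i-\epsilon_i)$ lies in the image of a floor, and hence in an irreducible hypersurface defined over $k$. It starts at $(x^U_{<i},\varphi_i^U)$, so
$$F_i^U\big(\gamma_{<i}(s),\,\gamma_i(s)-\epsilon_i\big)=0.$$
By the implicit function theorem, these equations successively determine $\gamma_{j+1},\dots,\gamma_n$ near $s=0$. Analyticity then determines $\gamma$.

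Each hypersurface $F_i^U=0$ is invariant under conjugation, by its uniqueness. So $\bar\gamma$ satisfies the same equations, and $\gamma$ is real.

Since $\varphi_j^U$ is not attained, $\gamma(1)\notin U$. Thus $\gamma$ contains a point outside the interior of $S$. This point is a limit of points outside $S$. Take $y_j^U$ to be one of them, close enough to serve for the finitely many $g$. ∎

Say that a tree *misses* $(U,j)$ if $y_j^U$ is defined and the tree gives the same answer on $x^U$ and $y_j^U$. Since $x^U\in S$ and $y_j^U\notin S$,
$$\Pr_T[\,T\text{ misses }(U,j)\,]\le2\delta.\tag{4}$$

### 4.2 The Descent

Fix a tree $T$ and a component $U$. Let $g$ be the polynomial of the leaf reached by $x^U$. Put $X_n=X_g$ and $z_n=x^U$, which lies in $X_n$ by genericity.

Suppose that we have a $j$-stage $X_j$ and a point $z_j\in X_j$ over $x^U_{\le j}$. Call level $j$ *open* if $\sigma_j^U$ lifts to a path in $X_j$ starting at $z_j$, and *blocked* otherwise.

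- If the level is blocked, put $G_j=1$.
- If it is open and $F_j^U\in\mathcal{F}_j$, put $G_j=F_j^U$.
- Otherwise, stop.

In the first two cases $z_j\in X_j[G_j]$ by genericity, and $\sigma_j^U$ has no lift to $X_j[G_j]$ starting at $z_j$. By condition 2 and the properness of $Y'\to\mathbb{P}^j$, the part $0\le s<1$ does lift. The fiber over $\sigma_j^U(1)$ is finite, so this lift converges to a point $z_{j-1}\in Y'\setminus X_j[G_j]$.

By Lemma 7(b), $z_{j-1}$ lies in a floor $X_{j-1}$ of $X_j[G_j]$, and $z_j$ is an $\epsilon_j$-lift of $z_{j-1}$. We continue at level $j-1$.

**Lemma 10.** *If level $j$ is open, then $T$ misses $(U,j)$.*

*Proof.* The lift of $\sigma_j^U$ is a marked path starting at $z_j$. By condition 3, it gives marked paths starting at $z_{j+1},\dots,z_n=x^U$ in turn. The last of them lies in $X_g$. By Lemma 9, $x^U$ and $y_j^U$ reach the same leaf. ∎

A completed descent can be reversed. The stage $X_0$ is the single point $z_0$, and each $z_j$ is one of at most $e(X_{j-1})$ lifts of $z_{j-1}$. Since $z_n$ determines $U$, we obtain:

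$(\ast)$ *A given sequence $X_n,G_n,X_{n-1},\dots,G_1,X_0$ arises from at most $\prod_{j=0}^{n-1}e(X_j)$ components.*

### 4.3 Arbitrary Sets

*Proof of Theorem 1.* Take $c=2n+1$, $\mathcal{F}_j=\emptyset$ and $\delta=1/(4n)$. Then $h'=O(h\log n+n)$.

By (4) and Lemma 10, the descent for a given $U$ has all $n$ levels blocked with probability at least $1/2$. So some tree blocks all levels for at least $N/2$ components. Each of these descents yields a corner of $X_g$, where $g$ is the polynomial of one of at most $3^{h'}$ leaves. Each $g$ is computed by at most $2h'$ operations. Combining $(\ast)$, (3) and Lemma 8,
$$N/2\le3^{h'}\cdot2^{n(n+1)/2}\cdot2^{2h'+1}(2h'+2n+3)^n.$$
Since $n\log(2h'+2n+3)=O(h'+n\log n)$, we get $\log N=O(h'+n^2)$. ∎

### 4.4 Sets of Bounded Degree

With constant error, a constant fraction of the levels may be open. At such a level we supply the missing polynomial $F_j^U$ and pay for its information content. The following lemma, proved in Appendix C, makes this possible.

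**Lemma 11.** *Let $S$ be bounded and defined in degree at most $d$. There are a countable field $k_0$ and finite sets $\mathcal{F}_j$ of irreducible polynomials of degree $d^{O(n)}$ with the following property. Let $U$ be a component, and let $a\in\mathbb{R}^{j-1}$ lie in its projection and have coordinates algebraically independent over $k_0$. Then some member of $\mathcal{F}_j$ vanishes at $\big(a,\ \inf\{x_j:x\in U,\ x_{<j}=a\}\big)$.*

*Proof of Theorem 2.* Use these sets $\mathcal{F}_j$, a sufficiently large $c=d^{O(n)}$, and a field $k\supseteq k_0$. Then $F_j^U\in\mathcal{F}_j$ always, so every descent is completed.

Take $\delta=1/4$, so that $h'=O(h+n)$. Let $V$ be the maximum of $v(X_g)$ over all leaves. For either kind of tree, Lemma 8 gives
$$\log V=O(h+n^2\log d).$$

Choose a component uniformly at random, and let $\mathbf{F}_j$ be its $j$th polynomial. Put
$$\pi_j(U)=\Pr\big[\mathbf{F}_j=F_j^U\ \big|\ \mathbf{F}_i=F_i^U\text{ for all }i>j\big].$$
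The chain rule for entropy gives
$$\sum_j\mathbb{E}_U\log\frac1{\pi_j(U)}\le\log N.\tag{5}$$

Let $I(T,U)$ be the set of open levels. We claim that, for every tree $T$,
$$\sum_U\ \prod_{j\in I(T,U)}\pi_j(U)\ \le\ B:=3^{h'}\,2^n\,2^{n(n+1)}\,V.\tag{6}$$

Fix a leaf and a set $I\subseteq\{1,\dots,n\}$. Consider all sequences $X_n,G_n,\dots,G_1,X_0$ in which $X_n$ is the stage of this leaf, $X_{j-1}$ is a floor of $X_j[G_j]$, $G_j\in\mathcal{F}_j$ for $j\in I$, and $G_j=1$ otherwise. The image of $X_{i-1}$ determines an irreducible hypersurface in $\mathbb{C}^i$. If the sequence comes from $U$, this hypersurface is $F_i^U=0$.

For $j\in I$, let $q_j$ be the probability that $\mathbf{F}_j=G_j$, conditioned on $\mathbf{F}_n,\dots,\mathbf{F}_{j+1}$ defining the hypersurfaces determined by $X_{n-1},\dots,X_j$. Set $q_j=0$ if the condition has probability zero. For $j\notin I$, let $q_j=1$.

By $(\ast)$, this leaf and this $I$ contribute to (6) at most
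$$\sum_{\text{sequences}}\ \prod_{j=1}^n q_j\,e(X_{j-1}).$$
Once the sequence is fixed down to $X_j$, inequality (2) and Lemma 7(a) give
$$\sum_{G_j}q_j\sum_{X_{j-1}}e(X_{j-1})\,v(X_{j-1})\le4^j\,v(X_j).$$
Applying this for $j=1,\dots,n$ bounds the contribution by $2^{n(n+1)}V$. Summing over the leaves and the sets $I$ proves (6).

By concavity of the logarithm, (6) implies
$$\log N\le\log B+\mathbb{E}_U\sum_{j\in I(T,U)}\log\frac1{\pi_j(U)}.$$
Now average over $T$. By (4) and Lemma 10, $\Pr_T[j\in I(T,U)]\le1/2$ for every $U$ and $j$. With (5), this gives $\log N\le\log B+\frac12\log N$. Hence $\log N\le2\log B=O(h+n^2\log d)$. ∎

## 5 Higher Betti Numbers

*Proof of Theorem 3.* Let $\Omega=\bigcup_{i=1}^m(2i,2i+1)$. Let $f:\{0,1\}^n\to\{0,1\}$ be computed by the complete ternary tree of majority gates of height $t$. Put
$$S=\{x:\ f(\mathbf{1}_\Omega(x_1),\dots,\mathbf{1}_\Omega(x_n))=1\}.$$
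The set is open because $f$ is monotone. Any point outside $S$ can be perturbed into the interior of the complement, by moving its coordinates that are endpoints of $\Omega$ slightly away from $\overline\Omega$. So $S$ is the interior of its closure.

To evaluate a gate, evaluate two random children, and the third only if they disagree. This uses at most $8/3$ children in expectation, and hence at most $(8/3)^t\le n^{0.9}$ leaves. Each leaf costs $O(\log m)$ comparisons. Stopping at three times this bound on the expected cost gives error at most $1/3$.

The compactly supported Euler characteristic $\chi_c$ is additive and multiplicative. We have $\chi_c(\Omega)=-m$ and $\chi_c(\mathbb{R}\setminus\Omega)=m-1$. Since $S$ is an open $n$-manifold,
$$\chi(S)=(-1)^n\chi_c(S)=\sum_{z\in\{0,1\}^n}f(z)\,m^{|z|}(1-m)^{n-|z|}.$$
If $m$ is replaced by $u\in[0,1]$, the right side is the probability that $f=1$ on independent bits of mean $u$. As a polynomial it is therefore the $t$-fold iterate of $P(u)=3u^2-2u^3$. Since $|P(u)|\ge|u|^3$ for $|u|\ge3$, we obtain $|\chi(S)|\ge m^{3^t}$. ∎

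## 6 Concluding Remarks

The number of full-dimensional components bounds randomized complexity for all semialgebraic sets, while the Euler characteristic does not do so in the same form. We do not know whether $\log N=O(h+n)$ holds in general.

The additive term $n^2$ comes from the factor $2^r$ in Lemma 7(a), which pays for the ramification of the projections and for the singularities of the minimal model. Removing the factor $\log n$ from Theorem 1 would require a cheaper way to supply a missed wall of very high degree.

## Appendix A: Proof of Lemma 7

**The model.** Apply Lemma 4 to the compactification $(Y,D)$ of $X$. Since $v(X)\ge1$, we can take $\eta$ so small that $\operatorname{vol}(K_Y+D+\eta A+cH)\le2v(X)$.

Each step modifies only a union of curves contracted by $p$. No such curve meets $X$, where $p$ is étale. So $X$ is open in $Y'$. No divisor is extracted, so the prime divisors in $Y'\setminus X$ are exactly those of $D'$. Thus $D'$ contains the support of $H$, and
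$$E=Y'\setminus(X\cup D')$$
has dimension at most $r-2$.

Put $M=K_{Y'}+D'+\eta A'+cH$. A curve on which $K_{Y'}+D'+\eta A'$ is negative is not contracted by $p$, so it has $H$-degree at least one. Since $c\ge2r$, Lemma 5 shows that $M$ is nef. The steps preserve the sections of sufficiently divisible multiples of $K_Y+D+\eta A+cH$, because $H$ is pulled back from the base. Hence
$$M^r\le2v(X).\tag{7}$$

**The floors.** Call a prime divisor $Z\subseteq D'$ *horizontal* if it is not contained in $H$ and $x_{<r}$ maps it dominantly to $\mathbb{C}^{r-1}$. Its floor $W$ is obtained by removing from $Z$:

1. the singular points of $Y'$ and the points of the other prime divisors of $D'$;
2. the points where $Z$ is singular or $x_{<r}|_Z$ is not étale;
3. the points over the closure of the set of $a\in\mathbb{C}^{r-1}$ above which $E$ has infinitely many points.

The closure in step 3 has dimension at most $r-3$, so that step removes no divisor of $Z$. By resolution of singularities, we make $W$ a stage whose compactification maps to $Z$.

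Over $\mathbb{C}^r$, the complement of $X$ and the floors lies in the non-horizontal divisors and in sets of dimension at most $r-2$. Its image in $\mathbb{C}^{r-1}$ is not dense. Since floors are étale over $\mathbb{C}^{r-1}$, this proves (b).

**Local form.** Near $w\in W$, let $\tau$ be a local equation of $Z$ and put $y=x_{<r}$. Then $(y,\tau)$ are analytic coordinates on $Y'$. Write
$$x_r=\varphi(y)+\tau^e u,$$
with $u$ not divisible by $\tau$. The Jacobian of $p$ is $\tau^{e-1}(eu+\tau\,\partial_\tau u)$. Its zero set is a divisor disjoint from $X$, so near $w$ it lies in $Z$. The second factor is not divisible by $\tau$ and is therefore a unit. Hence $u$ is a unit, and after rescaling $\tau$,
$$x_r=\varphi(y)+\tau^e.\tag{8}$$
Here $e-1$ is the multiplicity of $Z$ in the ramification divisor of $p$. Set $e(W)=e$.

**Lifting.** By (8), a path as in (c) has $e$ possible germs at $w$. Each has at most one continuation in $X$, since $p$ is étale there. This proves (c).

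For (d), cover $\gamma$ by finitely many charts (8). For small $\epsilon_0>0$, the solutions of $\tau^e=t$ patch to $e$ continuous maps
$$\Gamma_i:[0,1]\times[0,\epsilon_0]\to Y'.$$
They satisfy $\Gamma_i(s,0)=\gamma(s)$, have coordinates $(x_{<r}(\gamma(s)),\,x_r(\gamma(s))+t)$, and avoid $D'$ for $t>0$.

It remains to avoid $E$. The set $x_{<r}(E)$ lies in a proper subvariety of $\mathbb{C}^{r-1}$ defined over $k$. Since $\gamma$ is analytic and $\gamma(0)$ is generic, $\gamma(s)$ lies over this subvariety for only finitely many $s$. By step 3, $E$ has finitely many points over each such $x_{<r}(\gamma(s))$. So, after decreasing $\epsilon_0$, we have $\Gamma_i(s,t)\in X$ for all $t>0$.

For $\epsilon\le\epsilon_0$, the $\epsilon$-lifts of $\gamma(0)$ are the points $\Gamma_i(0,\epsilon)$. The required paths are $\Gamma_i(\cdot,\epsilon)$, which are analytic because $p$ is étale on $X$.

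**Volumes.** First let $r\ge2$. Let $B_Z$ be the sum of the prime divisors of $Z$ that miss $W$. Apply Lemma 6 with $\Delta=D'+\eta A'$ to obtain $\Theta$. The form $dx_1\wedge\dots\wedge dx_{r-1}$ has a pole of order $r$ at infinity on $\mathbb{P}^r$. Its pullback to $Z$ is nonzero, and so defines an effective divisor $R_Z\sim K_Z+rH$.

Divisors removed in step 1 have coefficient at least $1/2$ in $\Theta$. The remaining ones, removed in step 2, occur in $R_Z$. Thus $B_Z\le2\Theta+R_Z$, and
$$K_Z+B_Z+cH\ \preceq\ 2(K_Z+\Theta)+(c+r)H\ \preceq\ 2M|_Z.$$
The divisor at infinity of the stage $W$ records the poles of $x_1,\dots,x_{r-1}$, so it is at most the pullback of $H$. Pushing forward to $Z$ gives
$$v(W)\le2^{r-1}M^{r-1}\cdot Z.$$
For $r=1$ this holds trivially.

Finally, $K_{Y'}+(r+1)H$ is equivalent to the ramification divisor, which contains each $Z$ with multiplicity $e(W)-1$. The divisor $D'$ contains $Z$ once more. Hence $\sum_Ze(W)Z\preceq M$. Since $M$ is nef, (7) gives
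$$\sum_We(W)\,v(W)\le2^{r-1}M^r\le2^r\,v(X).$$
This proves (a). ∎

## Appendix B: Proof of Lemma 8

The pushforward of $K_Y+D+cH$ to $\mathbb{P}^n$ has degree at most $\deg g+c$. This gives the first bound.

For the second, introduce a variable for each operation, and a variable $w$ for $1/g$. This identifies $X_g$ with a closed subvariety $\Gamma\subseteq\mathbb{C}^{n+\ell+1}$ cut out by $\ell+1$ equations of degree at most two. Their Jacobian with respect to the new variables is triangular, with determinant $g$.

Let $\omega=dx_1\wedge\dots\wedge dx_n/g$. By Cramer's rule, the wedge of the differentials of any $n$ coordinates equals $\omega$ times a maximal minor of the full Jacobian, up to sign. Such a minor has degree at most $\ell+1$.

Let $\Gamma'$ be the normalization of the projective closure of $\Gamma$, and let $L$ be the pullback of the hyperplane at infinity. Bézout's theorem gives $L^n\le2^{\ell+1}$.

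Consider a prime divisor $P$ of multiplicity $\mu\ge1$ in $L$. Every coordinate has a pole of order at most $\mu$ along $P$, and some coordinate $u_1$ attains this order. The normalization is finite. Hence there are coordinates $u_2,\dots,u_n$ such that the ratios $u_i/u_1$, $i\ge2$, are algebraically independent on $P$. The form
$$du_1\wedge\dots\wedge du_n=u_1^{n-1}\,du_1\wedge d(u_2/u_1)\wedge\dots\wedge d(u_n/u_1)$$
then has a pole along $P$. Dividing by the corresponding minor gives $\operatorname{ord}_P\omega\le(\ell+1)\mu$.

A section of $m(K_Y+D+cH)$ has the form $f\omega^m$, with $f$ regular on $\Gamma$. Logarithmic pluricanonical forms remain logarithmic under blow-ups, and $\operatorname{ord}_PH\le\mu$. So $\operatorname{ord}_P(f\omega^m)\ge-m-mc\mu$, and therefore
$$\operatorname{ord}_Pf\ge-m(\ell+c+2)\mu.$$
Thus $f\in H^0(\Gamma',m(\ell+c+2)L)$, which gives $v(X_g)\le(\ell+c+2)^nL^n$. ∎

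## Appendix C: Proof of Lemma 11

We use the standard critical point method (see [BPR06]). Let $f_1,\dots,f_m$ be the nonzero polynomials defining $S$, and let $k_1$ be the field generated by their coefficients. Choose positive reals $b_1,\dots,b_m$ that are algebraically independent over $k_1$, and put $k_0=k_1(b_1,\dots,b_m)$. Write $\nabla$ for the gradient in $x_j,\dots,x_n$.

For $J\subseteq\{1,\dots,m\}$ with $|J|\le n$, and signs $\theta_i=\pm1$, let $\Lambda_{J,\theta}$ be the set of real $(x_1,\dots,x_j,\eta)$ for which some real $x_{j+1},\dots,x_n$ and $\lambda_i$ satisfy
$$f_i(x)=\theta_ib_i\eta\quad(i\in J),\qquad\sum_{i\in J}\lambda_i\nabla f_i(x)=\nabla x_j.$$
For fixed $(x_{<j},\eta)$, the possible values of $x_j$ are critical values of the polynomial $x_j-\sum_{i\in J}\lambda_i(f_i-\theta_ib_i\eta)$ in the variables $x_j,\dots,x_n,\lambda$. They are finite in number, so $\Lambda_{J,\theta}$ has empty interior.

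Eliminating one block of at most $2n$ quantified variables describes $\Lambda_{J,\theta}$ by polynomials of degree $d^{O(n)}$ [BPR06, Thm. 14.16]. Since the interior is empty, each point of $\Lambda_{J,\theta}$ is a zero of one of the nonzero polynomials $G$ in this description. Divide each $G$ by the highest power of $\eta$ that divides it, and set $\eta=0$. Let $\mathcal{F}_j$ consist of the irreducible complex factors of the resulting nonzero polynomials.

Now take $U$ and $a$ as in the statement, and let $\varphi$ be the infimum. No $f_i$ vanishes identically on the fiber $x_{<j}=a$. So $\varphi$ is the infimum of $x_j$ on some connected component $Q\subseteq U$ of $\{\prod_if_i\ne0\}$ within that fiber.

For small rational $\eta>0$, the set
$$\{x\in Q:\ |f_i(x)|\ge b_i\eta\text{ for all }i\}$$
is nonempty and compact. The minimum $\varphi_\eta$ of $x_j$ on it tends to $\varphi$ as $\eta\to0$.

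Let $J$ be the set of constraints active at a minimizer, with signs $\theta_i$. The coordinates of $(a,(\theta_ib_i\eta)_{i\in J})$ are algebraically independent over $k_1$. This point is therefore a regular value of the map $x\mapsto(x_{<j},(f_i(x))_{i\in J})$. So the gradients $\nabla f_i$, $i\in J$, are independent at the minimizer. Hence $|J|\le n$, Lagrange multipliers exist, and $(a,\varphi_\eta,\eta)\in\Lambda_{J,\theta}$.

Some single $G$ vanishes at these points along a sequence $\eta\to0$. Dividing out its power of $\eta$ and passing to the limit shows that a member of $\mathcal{F}_j$ vanishes at $(a,\varphi)$. ∎
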